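\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem*{main}{Main Theorem}
\numberwithin{equation}{section}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathfrak{M}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\title{A short proof of the ternary Goldbach theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Helfgott proved in 2013 that each odd integer from $7$ onwards is a sum of three primes. We give a much shorter proof.

We keep the framework of the circle method, and we quote two published computations: Platt's on zeros of $L$-functions, and that of Helfgott and Platt on small odd numbers. The major-arc, minor-arc and large-sieve estimates are all proved here, with no further use of a computer. The main point is a choice of parameters in Vaughan's identity for which no cancellation in sums of the M\"obius function is needed.
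\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Results}
Our subject is the following theorem of Helfgott \cite{H3}, which answered a question going back to Goldbach and Euler.

\begin{main}
If $N\geq 7$ is odd, then $N=p_1+p_2+p_3$ for some primes $p_1,p_2,p_3$.
\end{main}

The analytic argument below covers $N\geq 8.875\cdot 10^{30}$. Smaller $N$ were checked in \cite{HP}. Apart from that check, we use Platt's finite verification of the generalized Riemann hypothesis (GRH) and a few standard explicit inequalities, all stated in \S\ref{s:quoted}. No estimate from \cite{H1,H2,H3} is used, nor any other known bound for exponential sums over primes. The numerical work left to the reader can be done on a pocket calculator.

Brevity has a price. The analytic part of \cite{H3} starts at $10^{27}$ and needs conductors only up to $3\cdot 10^5$, whereas we use the full ranges of the two published computations. Our minor-arc bound is also weaker than that of \cite{H1}.

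\subsection{History}
We mention only what bears on the present proof; see \cite[Ch.~1]{H4} for a full account.

\subsubsection{Large $N$}
Hardy and Littlewood \cite{HL} treated large odd $N$ under a hypothesis on zeros of $L$-functions, and Vinogradov \cite{Vin} removed the hypothesis. By 2002, ``large'' could be taken to mean $N\geq e^{3100}$ \cite{LW}. Results valid for all $N$ were obtained with more summands: six for even numbers by Ramar\'e \cite{Ram95}, and five for odd numbers by Tao \cite{Tao}. Helfgott's proof occupies the three papers \cite{H1,H2,H3}, later reworked as the book \cite{H4}.

Its core is an explicit minor-arc bound whose leading term carries no power of $\log N$. Other bounds of this kind are due to Daboussi \cite{Dab}, Ramar\'e \cite{Ram10} and Srivastav \cite{Sri}; their constants or ranges do not suit the present purpose.

\subsubsection{Small $N$}
The binary Goldbach conjecture has been checked up to $4\cdot 10^{18}$ \cite{OSHP}. Helfgott and Platt \cite{HP} combined this with a chain of primes to reach $8.875\cdot 10^{30}$ in the ternary problem.

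\subsubsection{The route through GRH}
Deshouillers, Effinger, te Riele and Zinoviev \cite{DERZ} deduced the Main Theorem from GRH. A machine-checked proof of GRH for Dirichlet $L$-functions, due to Alp\"oge with Claude, has very recently appeared; see the accounts \cite{AC,Liu}. This yields a second proof of the Main Theorem. It needs far less numerical computation, but it moves the difficulty into a much deeper theorem, whose written proof in \cite{Liu} takes more than forty sections. We use neither GRH nor any zero-free half-plane.

\subsection{Main ideas}
The plan is Helfgott's. There is a fixed number of major arcs, treated by Platt's computation. On the minor arcs, one prime is handled by a pointwise bound and the other two by an $\ell_2$ bound of large-sieve type. Each of the three steps is carried out differently here.

\subsubsection{Smoothing and the major arcs}
We use the weights $t^ke^{-t}/k!$, of which the case $k=0$ is in \cite{HL}. Their Fourier transforms are powers of one linear function, and their Mellin transforms are Gamma functions. The same weights serve on both kinds of arcs.

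\subsubsection{Exponential sums}
Let $\alpha=a/q+\beta$ and $r=q\max(1,2x|\beta|)$, where $x$ is the length of the sum. We apply Vaughan's identity \cite{Vau} with the product $UV$ of its parameters close to $x$, as in \cite{Tao,H1}. Also from those papers come the removal of small prime factors \cite{Tao}, the separate treatment of multiples of $q$, and the aim of gaining from $\beta$ as well as from $q$ \cite{H1}.

What we change is that $U$, the range of the M\"obius function, is only $5r\log r$. The main terms of the two type I sums then cancel, up to $O(\log r)$, for each value of the M\"obius variable separately. Thus $|\mu|\leq 1$ is all we need. The other type I terms are bounded by one count of fractions (Lemma \ref{l:frac}).

The type II sum takes a single application of Cauchy--Schwarz, with no dyadic decomposition, followed by the Brun--Titchmarsh inequality. Sieving the prime variable of a bilinear form in this way is an old device; see \cite{MV77,Dab,H1}.

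\subsubsection{The large sieve}
The idea of using the large sieve for primes to remove a logarithm from the $\ell_2$ norm is Heath-Brown's (see \cite[\S 5.1]{H3}). Following Selberg (see \cite[Thm.~7A]{Bom}) and Ramar\'e \cite{Ram09}, Helfgott expands this norm in primitive characters, bounds it for each size of arcs, and then sums by parts. This requires a sharp bound for a quotient of sieve sums, which is the longest computation in \cite{H3}.

We use the same expansion, but insert the pointwise bound \emph{before} taking the worst character. The quotient is then replaced by a convergent Euler product. The result is also numerically better, and this helps to pay for our cruder pointwise bound.

\subsection{Dependencies}
Sections \ref{s:maj} and \ref{s:exp} are independent of each other. Section \ref{s:l2} uses Lemma \ref{l:char}. Section \ref{s:min} combines \S\ref{s:exp} and \S\ref{s:l2}. Two elementary lemmas are left to the appendix.

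\section{Preliminaries}

\subsection{Notation}
The symbols $\mu,\phi,\Lambda,\vartheta,\psi$ have their usual meanings, $\gamma$ is Euler's constant, $p$ is a prime and $e(t)=e^{2\pi it}$. A term $O^*(B)$ has modulus at most $B$. Throughout, $N\geq 8.875\cdot10^{30}$ is odd, and
\[
x=\frac N{13}\geq 6.8\cdot 10^{29},\qquad \LL=\log x\geq 68.69,\qquad R=4\cdot10^5 .
\]
Numerical bounds for decreasing expressions such as $\LL^ax^{-b}$ are obtained by evaluating at $x=6.8\cdot 10^{29}$.

For $\beta\in\R$, put
\[
\delta=2\pi x\beta,\qquad z=1-i\delta,\qquad \Delta=\max(1,2x|\beta|),
\]
so that $\Delta\leq|z|\leq\sqrt{1+\pi^2}\,\Delta$. The \emph{level} of a representation $\alpha=a/q+\beta$, $(a,q)=1$, is $r=q\Delta$. Let $\M(Y)\subset\R/\Z$ be the set of points having a representation of level at most $Y$. It is the union of the arcs $|\beta|\leq Y/2qx$ around the fractions $a/q$ with $q\leq Y$. For $Y\leq\sqrt x$ these arcs do not overlap, since $Y/2qx+Y/2q'x\leq 1/qq'$. The major arcs are $\M=\M(R)$, and $\mathfrak m$ is their complement.

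\subsection{Quoted results}\label{s:quoted}
The two computations are as follows.
\begin{itemize}
\item[(HP)] Every odd integer in $[7,\,8.875\cdot10^{30}]$ is a sum of three primes \cite{HP}.
\item[(P)] If $\chi$ is primitive modulo $q\leq R$, the non-trivial zeros $\rho$ of $L(s,\chi)$ with $|\Im\rho|\leq10^8/q$ have real part $1/2$ (\cite{Pl16}; for $q=1$, see \cite{Pl17}).
\end{itemize}
Let $n(t,\chi)$ count the non-trivial zeros with $|\Im\rho|\leq t$, for $\chi$ primitive modulo $q$. A weak form of \cite[Thm.~1.1]{BMOR} (of \cite{Ros}, if $q=1$) is
\begin{equation}\label{e:zeros}
n(t,\chi)\leq \tfrac13\,t\log qt\qquad(t\geq250,\ qt\geq10^8).
\end{equation}
By \cite{RS75} (or the stronger \cite[Thm.~4.2]{Dus}) and \cite[Thm.~13]{RS62},
\begin{equation}\label{e:cheb}
|\vartheta(t)-t|\leq\frac t{40\log t}\quad(t\geq10^9),\qquad \psi(t)-\vartheta(t)\leq1.43\sqrt t\quad(t>0).
\end{equation}
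In particular, $|\vartheta(t)-t|\leq t/800$ and $\psi(t)\leq1.002\,t$ for $t\geq10^9$. We also use Mertens' estimate $\sum_{n\leq t}\Lambda(n)/n=\log t+O^*(2)$.

The Brun--Titchmarsh inequality \cite[Thm.~2]{MV73} states that
\begin{equation}\label{e:BT}
\#\{y<p\leq y+h:\ p\equiv c \bmod q\}\leq\frac{2h}{\phi(q)\log(h/q)}
\end{equation}
for $y>0$, $h>q$ and $(c,q)=1$. Lastly, $G(y)=\sum_{k\leq y}\mu^2(k)/\phi(k)$ satisfies
\begin{equation}\label{e:G}
\log y+1.07\leq G(y)\leq\log y+1.471\qquad(y\geq6),
\end{equation}
by \cite[Lem.~7]{MV73} and \cite[\S3]{Ram95}.

\subsection{Sums and integrals}
Let $F\geq0$ be monotone or unimodal on an interval, so that the sets $J=\{F>\lambda\}$ are intervals. If a measure $\nu$ satisfies $\nu(J)\leq c_1|J|+c_2$ for all these $J$, then integration over $\lambda$ gives
\begin{equation}\label{e:layer}
\int F\,d\nu\leq c_1\int F(t)\,dt+c_2\sup F .
\end{equation}

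\subsection{Smoothing functions}
Let $\eta_k(t)=t^ke^{-t}/k!$ for $t\geq0$. Then
\begin{equation}\label{e:FT}
\int_0^\infty\eta_k(t/x)e(\beta t)\,dt=xz^{-k-1}.
\end{equation}
For $k\in\{1,5\}$ and a Dirichlet character $\chi$, define
\[
S_{k,\chi}(\alpha)=\sum_{p>\sqrt x}\chi(p)\,\eta_k(p/x)\,e(\alpha p)\log p ,
\]
and write $S_k$ when $\chi=1$. For these $k$ we have $\eta_k(t)\leq e^{-t/4}$. Hence \eqref{e:cheb} and partial summation give
\begin{equation}\label{e:pp}
\sum_{n\leq\sqrt x\text{ or $n$ not prime}}\Lambda(n)\eta_k(n/x)\leq(1.002+1.43\sqrt\pi)\sqrt x\leq4\sqrt x .
\end{equation}
If $q\leq\sqrt x$ and $(a,q)=1$, orthogonality of characters gives
\begin{equation}\label{e:gauss}
S_k(a/q+\beta)=\frac1{\phi(q)}\sum_{\chi\bmod q}\chi(a)\tau(\overline\chi)S_{k,\chi^*}(\beta),
\end{equation}
where $\chi^*$ is the primitive character inducing $\chi$. If $\chi$ has conductor $d$, then $|\tau(\overline\chi)|^2$ equals $d$ when $q/d$ is square-free and coprime to $d$, and vanishes otherwise \cite[Lem.~3.1]{IK}.

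\section{The integral over the major arcs}\label{s:maj}

\subsection{Sums twisted by a character}

\begin{lem}\label{l:char}
Let $k\in\{1,5\}$, let $\chi$ be primitive modulo $q$, and let $q\Delta\leq R$. Then
\[
S_{k,\chi}(\beta)=1_{q=1}\,xz^{-k-1}+O^*(10^{-6}x/q).
\]
\end{lem}

\begin{proof}
The Mellin transform of $\eta_k(t)e^{i\delta t}$ is
\[
M(s)=\frac1{k!}\int_0^\infty e^{-zt}t^{s+k-1}dt=\frac{\Gamma(s+k)}{k!\,z^{s+k}} .
\]
Trivially $|M(s)|\leq1$ for $0\leq\Re s\leq1$. Now turn the ray of integration through the angle $\pm1/4\Delta$, with the sign of $\Im s$. Since $\Re(ze^{\pm i/4\Delta})\geq\cos\frac14-\frac\pi4>\frac16$, we get
\begin{equation}\label{e:Mdecay}
|M(s)|\leq6^6e^{-|\Im s|/4\Delta}\qquad(-1/2\leq\Re s\leq1).
\end{equation}
Mellin inversion and a shift of the contour to $\Re s=-1/2$ yield
\[
\sum_n\Lambda(n)\chi(n)\eta_k(n/x)e(\beta n)=1_{q=1}\,xM(1)-\sum_\rho M(\rho)x^\rho+O^*(\sqrt x),
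\]
where $\rho$ runs over the non-trivial zeros. The error term is very generous. A zero at $s=0$ contributes at most $1$. The functional equation gives $|(L'/L)(-\frac12+it,\chi)|\leq\log q+6+2|t|$, so the shifted integral is less than $100$ by \eqref{e:Mdecay}.

Let $T=10^8/q\geq250\Delta$. By (P) and \eqref{e:zeros}, the zeros with $|\Im\rho|\leq T$ contribute at most
\[
n(T,\chi)\sqrt x\leq6.2\cdot10^8\sqrt x/q\leq7.6\cdot10^{-7}x/q.
\]
By \eqref{e:Mdecay} and \eqref{e:zeros}, the others contribute at most
\[
6^6x\sum_{j\geq1}n((j+1)T,\chi)\,e^{-62.5j}\leq10^{-12}x/q .
\]
We finish by \eqref{e:pp}, since $5\sqrt x\leq10^{-8}x/q$.
\end{proof}

\subsection{The major-arc total}

\begin{prop}\label{p:maj}
We have $\displaystyle\Re\int_\M S_5(\alpha)^2S_1(\alpha)e(-N\alpha)\,d\alpha\geq0.145\,x^2$.
\end{prop}

\begin{proof}
Put $\epsilon=10^{-6}x$. By \eqref{e:gauss} and Lemma \ref{l:char}, on $\M$,
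\[
S_k(a/q+\beta)=\frac{\mu(q)}{\phi(q)}\,xz^{-k-1}+O^*(\epsilon).
\]
Both main terms have modulus at most $m=\mu^2(q)x/(\phi(q)|z|^2)$. Replacing the three sums by their main terms therefore changes the integrand by at most $(m+\epsilon)^3-m^3\leq5\epsilon(m^2+\epsilon^2)$. Now $\int_\M m^2\leq G(R)x/4\leq3.6x$, and $\M$ has measure at most $R^2/x$. So the integral changes by at most $2\cdot10^{-5}x^2$. It becomes
\[
\sum_{q\leq R}\frac{\mu(q)c_q(N)}{\phi(q)^3}\int_{|\beta|\leq R/2qx}x^3z^{-14}e(-N\beta)\,d\beta ,
\]
where $c_q$ is Ramanujan's sum.

By \eqref{e:FT}, the integral over all of $\R$ is $x^2\eta_{13}(13)=0.10993\ldots x^2$. The omitted range lies in $|\delta|\geq\pi$ and contributes at most $x^2/13\pi^{14}<10^{-8}x^2$. Also $\sum_{q\leq R}\mu^2(q)/\phi(q)^2\leq G(R)<15$, and $\sum_{q>R}\phi(q)^{-2}<10^{-4}$ by Lemma \ref{l:phi} with $r=q$. Thus our integral equals $(\mathfrak S\,\eta_{13}(13)+O^*(10^{-4}))x^2$, where
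\[
\mathfrak S=\prod_{p\mid N}\Big(1-\frac1{(p-1)^2}\Big)\prod_{p\nmid N}\Big(1+\frac1{(p-1)^3}\Big).
\]
As $N$ is odd, $\mathfrak S$ is at least twice the twin-prime constant, so $\mathfrak S>1.3203$.
\end{proof}

\section{The exponential sum on the minor arcs}\label{s:exp}

\begin{thm}\label{t:exp}
Let $\alpha=a/q+\beta$ have level $r$, where $R\leq r\leq\sqrt{2x}$. Then
\[
|S_1(\alpha)|\leq\Big(0.066\Big(\frac Rr\Big)^{1/3}+\frac{0.17}\LL\Big)x .
\]
\end{thm}

The proof takes up this section.

\subsection{Vaughan's identity}
Write $r=Re^u$, so that $u\geq0$, and set
\[
K=\min(81e^{u/3},20\LL),\qquad U=5r\log r,\qquad V=\frac x{KU},\qquad W=\frac x{5r}.
\]
Then $K\geq81$, $KU\leq r^2$, $UW=x\log r$, and
\begin{equation}\label{e:par}
V\geq\frac{\sqrt x}{72\LL^2}>10^9,\qquad \log\frac WV=\log(K\log r)\leq6.96+0.42u .
\end{equation}
Let $f(n)=1_{(n,6)=1}\,\eta_1(n/x)e(\alpha n)$ and $b(n)=\sum_{d\mid n,\,d>U}\mu(d)$. Vaughan's identity
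\[
\Lambda=\mu_{\leq U}*\log-\mu_{\leq U}*\Lambda_{\leq V}*1+b*\Lambda_{>V}+\Lambda_{\leq V}
\]
and \eqref{e:pp} give
\begin{equation}\label{e:vau}
S_1(\alpha)=S_{\mathrm I}+S_{\mathrm{II}}+O^*(V+4\sqrt x),
\end{equation}
where
\begin{align*}
S_{\mathrm I}&=\sum_{d\leq U}\mu(d)\Big(\sum_kf(dk)\log k-\sum_{v\leq V}\Lambda(v)\sum_kf(dvk)\Big),\\
S_{\mathrm{II}}&=\sum_{v>V}\Lambda(v)\sum_nb(n)f(vn).
\end{align*}
We write $H(y)=\sum_{k\leq y,\,(k,6)=1}1/k$; this sum is bounded in Lemma \ref{l:H}.

\subsection{The type I sum}
Let $w_{m,j}=1-2\pi ix(\alpha-j/6m)$. For $(m,6)=1$, Poisson summation over the classes $k\equiv\pm1\bmod6$ gives
\begin{align}
\sum_kf(mk)&=\frac x{3m}\sum_{j\in\Z}\frac{\cos(\pi j/3)}{w_{m,j}^2},\label{e:poi1}\\
\sum_kf(mk)\log k&=\frac x{3m}\sum_{j\in\Z}\frac{\cos(\pi j/3)}{w_{m,j}^2}\Big(\log\frac x{mw_{m,j}}+1-\gamma\Big).\label{e:poi2}
\end{align}
The term with $j/6m=a/q$, present exactly when $q\mid6m$, will be called the \emph{main term}. The remaining terms are controlled by
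\[
\mathcal R(m)=\frac x{3m}\sum_{j:\ j/6m\neq a/q}|w_{m,j}|^{-2}.
\]

\begin{lem}\label{l:frac}
For every positive integer $v\leq V$, we have $\sum_{d\leq U}\mathcal R(dv)\leq1.21\,U$.
\end{lem}

\begin{proof}
Let $\Phi(t)=x/(1+4\pi^2x^2(t-\beta)^2)$, so that $\int_\R\Phi=1/2$. Write $6va/q=a'/q'$ in lowest terms; note that $q'\leq q$. Then
\[
\frac j{6dv}-\frac aq=\frac l{6vq'd},\qquad l=jq'-da' ,
\]
and each value of $l$ confines $d$ to one class $d_l$ modulo $q'$. Hence
\[
\sum_{d\leq U}\mathcal R(dv)=\frac1{3v}\sum_{l\neq0}\ \sum_{\substack{d\leq U\\ d\equiv d_l\bmod q'}}F_l(d),\qquad F_l(y)=\frac1y\,\Phi\Big(\frac l{6vq'y}\Big).
\]
With $\lambda=\pi xl/3vq'$, we have
\begin{equation}\label{e:Fl}
F_l(y)=\frac x{|z|^2y-2\delta\lambda+\lambda^2/y}.
\end{equation}
The denominator is convex, so $F_l$ is unimodal. By \eqref{e:layer}, the sum over $d$ is at most $\frac1{q'}\int_0^UF_l+\sup_{(0,U]}F_l$.

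In the integrals, substitute $t=l/6vq'y$. A given $t$ arises from $\lfloor6vq'U|t|\rfloor$ values of $l$. So the integrals contribute
\[
\frac1{3vq'}\int_\R\Phi(t)\,\frac{\lfloor6vq'U|t|\rfloor}{|t|}\,dt\leq U .
\]

It remains to sum the suprema. By \eqref{e:Fl}, $F_l\leq x/(2|\lambda z|-2\delta\lambda)$. Since $|z|^2-\delta^2=1$, for $l>0$ we obtain
\[
\frac{\sup F_l+\sup F_{-l}}{3v}\leq\frac{x|z|}{3v\lambda}=\frac{q'|z|}{\pi l}\leq\frac{1.05\,r}l .
\]
We use this for $l\leq r/4$. If $|l|>r/4$ and $y\leq U$, then $vy\leq x/K$, and so $t=l/6vq'y$ satisfies $|t|\geq rK/24qx\geq2|\beta|$. Thus $\Phi(t)\leq1/\pi^2xt^2$, whence $F_l(y)/3v\leq12q^2/\pi^2Kl^2$. Altogether the suprema contribute at most
\[
1.05\,r\Big(1+\log\frac r4\Big)+\frac{24r^2}{81\pi^2(r/4-1)}\leq1.05\,r\log r=0.21\,U.\qedhere
\]
\end{proof}

\begin{prop}\label{p:I}
We have $\displaystyle|S_{\mathrm I}|\leq1.213\,\frac xK+5.25\,\frac{x\log^2r}r+2U\LL$.
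\end{prop}

\begin{proof}
Only $d$ and $v$ coprime to $6$ occur. By Lemma \ref{l:frac}, the terms of \eqref{e:poi1} other than the main ones contribute at most $1.21U\psi(V)\leq1.213x/K$.

In \eqref{e:poi2}, with $m=d\leq U$, the last factor has modulus at most $\LL+2$ if $|w_{d,j}|\leq x$, and at most $|w_{d,j}|^{1/2}$ otherwise. The numbers $\Im w_{d,j}$ are more than $x/d$ apart, so the terms with $|w_{d,j}|>x$ total less than $1$ for each $d$. By Lemma \ref{l:frac} with $v=1$, the terms of \eqref{e:poi2} other than the main ones thus contribute at most $1.21U(\LL+2)+U\leq2U\LL$.

Put $c(m)=\frac13\cos(2\pi ma/q)$ if $q\mid6m$, and $c(m)=0$ otherwise. The main terms add up to
\begin{equation}\label{e:mainI}
\frac x{z^2}\sum_{\substack{d\leq U\\(d,6)=1}}\frac{\mu(d)}d\Big(c(d)\Big(\log\frac x{dz}+1-\gamma\Big)-\sum_{\substack{v\leq V\\(v,6)=1}}\frac{\Lambda(v)}v\,c(dv)\Big).
\end{equation}
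If $c(dv)\neq0$, then $d$ is a multiple of $q/(q,6v)$. As $H(U)\leq\frac12\log r$ by Lemma \ref{l:H},
\begin{equation}\label{e:cd}
\sum_{\substack{d\leq U\\(d,6)=1}}\frac{|c(dv)|}d\leq\frac{(q,6v)}{3q}H(U)\leq\frac{(q,v)}q\log r .
\end{equation}

If $(v,6q)=1$, then $c(dv)=c(d)$, because $v\equiv\pm1\bmod 6$. We group these $v$ with the first term of \eqref{e:mainI}. By Mertens' estimate, $\sum\Lambda(v)/v$ over them is $\log V+O^*(2+\log6q)$. Since $x/V=KU\leq r^2$, the resulting coefficient of $c(d)$ has modulus at most
\[
\log\frac{KU}d+\log|z|+\frac\pi2+(1-\gamma)+2+\log6q\leq3\log r+7\leq4\log r .
\]
This is the step at which $\log x$ disappears.

The remaining $v$ are powers of primes $p\geq5$ dividing $q$. For them,
\[
\sum_v\Lambda(v)\frac{(q,v)}v\leq\log q+\sum_{p\mid q,\ p\geq5}\frac{\log p}{p-1}\leq1.25\log q.
\]
By \eqref{e:cd} and $q|z|^2\geq r$, the modulus of \eqref{e:mainI} is at most $5.25\,x(\log r)^2/r$.
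\end{proof}

\subsection{The type II sum}
We first reduce to $v$ prime and at most $W$. Let
\[
B=\sum_{V<p\leq W}\log p\sum_nb(n)f(pn).
\]

\begin{lem}\label{l:trim}
We have $\displaystyle|S_{\mathrm{II}}-B|\leq0.8\,\frac{x\log^2r}r+0.034\,\frac x\LL$.
\end{lem}

\begin{proof}
Clearly $\sum_n|b(n)f(vn)|\leq\sum_{d>U}T(vd/x)$, where
\[
T(y)=\sum_{k\geq1}\eta_1(ky)=\frac y{2\cosh y-2}.
\]
If $v>W$, then $y=vd/x>\log r$, and so $T(y)\leq1.01ye^{-y}\leq1.01(\log r)^4/ry^3$. Also $\sum_{d>U}d^{-3}\leq0.51/U^2$ and $\sum_{v>W}\Lambda(v)v^{-3}\leq1.503/W^2$. As $UW=x\log r$, these $v$ contribute at most $0.8\,x(\log r)^2/r$.

For any $v>V$, the bound $T(y)\leq1/(y+y^3/12)$ gives
\[
\sum_{d>U}T\Big(\frac{vd}x\Big)\leq\frac xv\Big(\frac1U+\frac12\log(1+12K^2)\Big)\leq\frac xv(\log K+1.25).
\]
By \eqref{e:cheb}, the sum of $\Lambda(v)/v$ over non-prime $v>V$ is at most $2.86/\sqrt V$. By \eqref{e:par}, such $v$ contribute at most $2.86\sqrt{72}\,\LL(\log20\LL+1.25)x^{3/4}\leq0.034\,x/\LL$.
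\end{proof}

Next we put the Brun--Titchmarsh inequality in a form that holds over the whole range of $r$. Let $A=17e^{0.12u}$.

\begin{lem}\label{l:BT}
For $V<v\leq W$, $h\geq0$ and any integer $c$,
\[
\sum_{\substack{v\leq p\leq\min(v+h,W)\\p\equiv c\bmod q}}\log p\leq\frac Ar\Big(\Delta h+\frac v{20}\Big)+\log W .
\]
\end{lem}

\begin{proof}
If $\log W\leq A$, the trivial bound $(h/q+1)\log W$ suffices. Suppose that $\log W>A$, and let $\lambda=\log(V/20r)$. Since $\log20r\leq15.9+u$, \eqref{e:par} gives $\lambda\geq\log W-22.86-1.42u$. We claim that
\begin{equation}\label{e:theta}
\lambda>10\qquad\text{and}\qquad1+\frac{\log20r}\lambda\leq1.53\,e^{u/10}.
\end{equation}

For $u\leq8$, use $\log W\geq54.18-u$, which gives $\lambda\geq31.3-2.42u$. The left side of the second inequality is then at most $(47.2-1.42u)/(31.3-2.42u)$. This function is log-convex, so it is enough to test $u=0$ and $u=8$, where it is less than $1.51$ and $3.01$.

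For $u>8$, use $\log W>A\geq17e\cdot0.12u>5.54u$, which gives $\lambda\geq4.12u-22.86$. The left side is then at most $1+23.9/10.1<3.4<1.53e^{0.8}$. This proves \eqref{e:theta}.

In particular $V>q$, so we may assume that $(c,q)=1$. Our primes lie in $(v+h-h',v+h]$, where $h'=h+v/20\Delta\geq qe^\lambda$. They satisfy $\log p\leq\log(20\Delta h')=\log(h'/q)+\log20r$. By \eqref{e:BT}, \eqref{e:theta} and Lemma \ref{l:phi}, the sum is at most
\[
\frac{2h'}{\phi(q)}\cdot1.53\,e^{u/10}\leq2\cdot5.54\cdot1.53\,e^{0.12u}\,\frac{h'}q\leq\frac{Ah'}q.\qedhere
\]
\end{proof}

By Cauchy--Schwarz, $|B|^2\leq\Sigma_1\Sigma_2$, where
\[
\Sigma_1=\sum_{(n,6)=1}\frac{b(n)^2}ne^{-nV/x},\qquad
\Sigma_2=\sum_{n\geq1}ne^{nV/x}\Big|\sum_{V<p\leq W}\eta_1\Big(\frac{pn}x\Big)e(\alpha pn)\log p\Big|^2 .
\]

\begin{lem}\label{l:S1}
We have $\Sigma_1\leq0.61\sqrt K$.
\end{lem}

\begin{proof}
Since $|\mu|\leq1$, the number $b(n)^2$ is at most the number of pairs $(k,l)$ with $[k,l]\mid n$ and $n>U\max(k,l)$. An interval of length $y$ contains at most $y/3+2$ integers coprime to $6$. Recall that $V/x=1/KU$. By \eqref{e:layer}, a pair with $(kl,6)=1$ and $\max(k,l)=m$ contributes at most
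\[
\frac1{3[k,l]}\int_m^\infty e^{-y/K}\frac{dy}y+\frac{2e^{-m/K}}{Um}.
\]
The second terms total at most $4K/U<10^{-4}$. Factoring $[k,l]$ as $g\cdot(k/g)\cdot(l/g)$ with $g=(k,l)$, we see that the sum of $1/[k,l]$ over pairs with $m\leq y$ is at most $H(y)^3$. By Lemma \ref{l:H},
\[
\Sigma_1\leq\frac{1.031}3\int_1^\infty(y^{-1/2}+y^{-3/2})e^{-y/K}dy+10^{-4}.
\]
The integral is at most $\sqrt{\pi K}$, because
\[
\int_1^\infty y^{-3/2}e^{-y/K}dy\leq2e^{-1/K}\leq\int_0^1y^{-1/2}e^{-y/K}dy.\qedhere
\]
\end{proof}

\begin{lem}\label{l:S2}
We have $\displaystyle\frac{\Sigma_2}{x^2}\leq\frac Ar\Big(1.04\log\frac WV+2.68\Big)+3.54\,\frac{\log W}V$.
\end{lem}

\begin{proof}
Expand the square, and sum over $n$ by the Poisson identity
\[
\sum_{n\geq1}n^3e^{-nw}=6\sum_{j\in\Z}(w+2\pi ij)^{-4}\qquad(\Re w>0).
\]
Writing $h=p'-p$ and $s=2p-V$, we get by symmetry
\begin{equation}\label{e:S2}
\frac{\Sigma_2}{x^2}\leq12\sum_{V<p\leq p'\leq W}\ \sum_{l\equiv ah\bmod q}\frac{pp'\log p\log p'}{|s+h-2\pi ix(l/q+h\beta)|^4}.
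\end{equation}
For fixed $p$ and $l$, the prime $p'$ lies in one class modulo $q$.

\emph{Terms with $l\neq0$.} Here $|h\beta|\leq W|\beta|\leq1/10q$, so the denominator is at least $(1.8\pi xl/q)^4$. Bound $pp'$ by $W^2$ and apply Lemma \ref{l:BT}. Since $qW/x=1/5\Delta$, these terms total at most
\[
12\cdot1.002\cdot\frac{2\zeta(4)}{(9\pi\Delta)^4}\Big(1.05\,\Delta\frac Ar+\frac{\log W}W\Big)\leq10^{-4}\Big(\frac Ar+\frac{\log W}V\Big).
\]

\emph{Terms with $l=0$.} Fix $p$ and let $\kappa(h)=(p+h)/|s+h-i\delta h|^4$. This decreases for $h\geq0$: we have $h\leq s+h\leq4(p+h)$, and
\[
\frac{\kappa'(h)}{\kappa(h)}=\frac1{p+h}-\frac{4(s+h+\delta^2h)}{(s+h)^2+\delta^2h^2}.
\]
Moreover,
\[
\Delta\int_0^\infty\kappa(h)\,dh\leq\int_0^\infty\frac{p+y}{(s+y)^4}\,dy=\frac1{6s^2}+\frac p{3s^3}.
\]
This is clear if $\Delta=1$. If $\Delta>1$, then $|\delta|=\pi\Delta$, so $(s+2\Delta h)^2\leq(1+4/\pi^2)(s^2+\delta^2h^2)$. As $(1+4/\pi^2)^2<2$, we get $\kappa(h)\leq2(p+2\Delta h)/(s+2\Delta h)^4$, and the claim follows.

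By Lemma \ref{l:BT} and \eqref{e:layer}, applied to the sum over $p'$, the terms of \eqref{e:S2} with $l=0$ total at most
\[
\sum_{V<p\leq W}\Big(\frac ArF_1(p)+F_2(p)\log W\Big)\log p,
\]
where
\[
F_1(p)=\frac{2p}{s^2}+\frac{4p^2}{s^3}+\frac{3p^3}{5s^4},\qquad F_2(p)=\frac{12p^2}{s^4}.
\]
Both are decreasing functions of a real variable $p\geq V$, with $F_1(V)=6.6/V$ and $F_2(V)=12/V^2$. The substitution $y=s/V$ gives
\begin{align*}
\int_V^WF_1&=\int_1^{2W/V}\Big(\frac{y+1}{2y^2}+\frac{(y+1)^2}{2y^3}+\frac{3(y+1)^3}{80y^4}\Big)dy\leq\frac{83}{80}\log\frac{2W}V+1.932,\\
\int_V^WF_2&\leq\frac3{2V}\int_1^\infty\frac{(y+1)^2}{y^4}\,dy=\frac{3.5}V .
\end{align*}
Apply \eqref{e:layer} once more, with $\vartheta(t)-\vartheta(V)\leq\frac{801}{800}(t-V)+\frac V{400}$. We obtain
\[
\sum F_1(p)\log p\leq1.04\log\frac WV+2.675,\qquad \sum F_2(p)\log p\leq\frac{3.535}V.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{t:exp}}
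By \eqref{e:par}, $1.04\log(W/V)+2.68\leq9.92\,e^{0.045u}$. Also $\log r\log W\leq\LL^2/4$. Multiply the bounds of Lemmas \ref{l:S1} and \ref{l:S2}, using $K\leq81e^{u/3}$ in the first term, and $K\leq20\LL$, $r\leq\sqrt{2x}$ in the second:
\[
\frac{|B|^2}{x^2}\leq\frac{0.61\cdot9\cdot17\cdot9.92}R\,e^{(1/6+0.12+0.045-1)u}+\frac{342\,\LL^{7/2}}{\sqrt x}.
\]
The coefficient of $u$ is less than $-2/3$. Hence
\[
|B|\leq\Big(0.0482\,e^{-u/3}+\frac{0.073}\LL\Big)x .
\]
By Proposition \ref{p:I} and Lemma \ref{l:trim}, and since $V\leq0.01\,x(\log r)^2/r$, the rest of \eqref{e:vau} is at most $x$ times the sum of
\begin{gather*}
\frac{1.213}K\leq0.015\,e^{-u/3}+\frac{0.061}\LL,\qquad
6.1\,\frac{\log^2r}r\leq0.0026\,e^{-u/3},\\
\text{and}\qquad\frac{0.034}\LL+\frac{2U\LL+4\sqrt x}x\leq\frac{0.035}\LL .
\end{gather*}
The grand total is $(0.0658\,e^{-u/3}+0.169/\LL)x$. \qed

\section{The $\ell_2$ norm and the large sieve}\label{s:l2}

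The natural unit in this section is
\[
I=x\int_0^\infty\eta_5(t)^2dt=\int_\R x^2|z|^{-12}d\beta=\frac{63}{512}\,x .
\]

\subsection{The whole circle}

\begin{lem}\label{l:E}
We have $\int_{\R/\Z}|S_5(\alpha)|^2d\alpha\leq(\LL+1.9)I$.
\end{lem}

\begin{proof}
The integral equals $\sum_{p>\sqrt x}F(p)\log p$, where $F(t)=\eta_5(t/x)^2\log t$. On $t\geq\sqrt x$, the function $F$ is log-concave. Its maximum lies at some $t_0\leq5.01x$ and is at most $0.0308(\LL+1.62)$. By \eqref{e:cheb}, we may apply \eqref{e:layer} with $c_1=1+1/20\LL$ and $c_2=t_0/10\LL$. The mean of $t$ with respect to $\eta_5(t)^2dt$ is $5.5$, so $\int F\leq(\LL+\log5.5)I$, on bounding $\log t$ by its tangent at $5.5x$. The sum is therefore at most $(\LL+1.705+0.052+0.129)I$.
\end{proof}

\subsection{A weighted norm over arcs}
Almost every $\alpha\in\M(\sqrt x)$ has just one representation of level at most $\sqrt x$. Call that level $r(\alpha)$.

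\begin{prop}\label{p:l2}
We have
\[
\int_{\M(\sqrt x)\setminus\M}\Big(\frac R{r(\alpha)}\Big)^{1/3}|S_5(\alpha)|^2d\alpha\leq13.9\,I .
\]
\end{prop}

\begin{proof}
By \eqref{e:gauss} and orthogonality, for $q\leq\sqrt x$,
\[
\sum_{\substack{a\bmod q\\(a,q)=1}}|S_5(a/q+\beta)|^2=\sum_{\substack{dk=q\\(d,k)=1}}\frac d{\phi(d)}\frac{\mu^2(k)}{\phi(k)}\sideset{}{^*}\sum_{\chi\bmod d}|S_{5,\chi}(\beta)|^2 ,
\]
where the star restricts to primitive characters. Let $\nu$ be the measure on pairs $(d,\beta)$ given by $\sum^*_{\chi\bmod d}|S_{5,\chi}(\beta)|^2d\beta$. For any $g\geq0$ vanishing beyond $\sqrt x$, it follows that
\begin{equation}\label{e:id}
\int_{\M(\sqrt x)}g(r(\alpha))|S_5(\alpha)|^2d\alpha=\int g^*\,d\nu,
\end{equation}
where
\[
g^*(d,\beta)=\frac d{\phi(d)}\sum_{(k,d)=1}\frac{\mu^2(k)}{\phi(k)}\,g(kd\Delta).
\]
Divide the pairs into three sets:
\[
X_1:\ d\Delta=1,\qquad X_2:\ 1<d\Delta\leq R,\qquad X_3:\ R<d\Delta\leq\sqrt x .
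\]

\emph{The masses.} The range $\Delta>1$ contributes at most $x/11\pi^{12}<10^{-7}x$ to $I=\int x^2|z|^{-12}d\beta$. So Lemma \ref{l:char} gives $\nu(X_1)=(1+O^*(2\cdot10^{-5}))I$ and
\[
\nu(X_2)\leq2\cdot10^{-7}x+\sum_{d\leq R}\phi(d)\,\frac R{dx}\cdot2\Big(\frac{10^{-6}x}d\Big)^2\leq1.6\cdot10^{-6}x .
\]
For $X_3$, take $g=1$ on $[1,\sqrt x]$ in \eqref{e:id}. Since $d/\phi(d)=\sum_{m\mid d}\mu^2(m)/\phi(m)$, we have $g^*\geq G(\sqrt x/d\Delta)$. Lemma \ref{l:E} and \eqref{e:G} now give
\begin{equation}\label{e:X3}
\begin{aligned}
\int_{X_3}G\Big(\frac{\sqrt x}{d\Delta}\Big)d\nu&\leq(\LL+1.9)I-\Big(\frac\LL2+1.07\Big)\nu(X_1)\\
&\leq(0.50001\LL+0.831)I\leq1.563\,DI,
\end{aligned}
\end{equation}
where $D=\log(\sqrt x/R)+1.07\geq\LL/2-11.83>22.5$.

\emph{The weights.} Now let $g(r)=(R/r)^{1/3}$ for $R<r\leq\sqrt x$, and $g=0$ elsewhere. On $X_1$, partial summation and \eqref{e:G} give
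\[
g^*\leq\frac{R^{1/3}}3\int_R^\infty\Big(\log\frac tR+0.401\Big)t^{-4/3}dt=3.401 .
\]
In general $g^*\leq P(d)(R/d\Delta)^{1/3}$, with $P$ as in Lemma \ref{l:phi}. On $X_2$, this is at most $6.7R^{1/3}<500$. On $X_3$, writing $d\Delta=Re^u$, it is at most $6.7e^{-u/6}$.

We claim that $De^{-u/6}\leq G(\sqrt x/d\Delta)$ on $X_3$. If $u\geq D-3$, the left side is less than $1$, as $D>22.5$. If $0\leq u\leq D-3$, the right side is at least $D-u$ by \eqref{e:G}. The inequality $De^{-u/6}\leq D-u$ holds at both ends of this range, hence throughout by convexity. This proves the claim.

By \eqref{e:X3}, we conclude that
\[
\int g^*d\nu\leq(3.402+0.007+6.7\cdot1.563)I\leq13.9\,I.\qedhere
\]
\end{proof}

\section{The integral over the minor arcs}\label{s:min}

\begin{prop}\label{p:min}
We have $\displaystyle\int_{\mathfrak m}|S_5(\alpha)|^2|S_1(\alpha)|\,d\alpha\leq0.135\,x^2$.
\end{prop}

\begin{proof}
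On $\M(\sqrt x)\setminus\M$, apply Theorem \ref{t:exp} with $r=r(\alpha)$. For $\alpha\notin\M(\sqrt x)$, Dirichlet's theorem provides a representation with $q\leq\sqrt{2x}$ and $|\beta|\leq1/q\sqrt{2x}$. Its level lies in $(\sqrt x,\sqrt{2x}]$. Since $0.066(R/\sqrt x)^{1/3}\leq0.004/\LL$, Theorem \ref{t:exp} gives $|S_1(\alpha)|\leq0.174\,x/\LL$ for such $\alpha$.

By Proposition \ref{p:l2} and Lemma \ref{l:E}, the integral is at most
\[
\Big(0.066\cdot13.9+0.174\,\frac{\LL+1.9}\LL\Big)xI\leq1.097\cdot\frac{63}{512}\,x^2<0.135\,x^2.\qedhere
\]
\end{proof}

\section{Conclusion: proof of the Main Theorem}

Let $N\geq8.875\cdot10^{30}$ be odd. By Propositions \ref{p:maj} and \ref{p:min},
\begin{multline*}
\sum_{\substack{p_1+p_2+p_3=N\\p_1,p_2,p_3>\sqrt x}}\eta_5\Big(\frac{p_1}x\Big)\eta_5\Big(\frac{p_2}x\Big)\eta_1\Big(\frac{p_3}x\Big)\log p_1\log p_2\log p_3\\
=\int_{\R/\Z}S_5(\alpha)^2S_1(\alpha)e(-N\alpha)\,d\alpha\geq0.145\,x^2-0.135\,x^2>0 .
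\end{multline*}
The sum is therefore not empty. All smaller odd $N\geq7$ are covered by (HP). \qed

\appendix
\section{Elementary estimates}

\begin{lem}\label{l:phi}
Let $q\leq r=Re^u$, where $u\geq0$. Then
\[
\frac q{\phi(q)}\leq5.54\,e^{u/50},\qquad P(q):=\frac q{\phi(q)}\sum_{(k,q)=1}\frac{\mu^2(k)}{\phi(k)k^{1/3}}\leq6.7\,e^{u/6}.
\]
\end{lem}

\begin{proof}
Let $q$ have $n$ distinct prime factors, and let $p_i$ be the $i$th prime. If $n\geq7$, then
\[
e^u\geq(510510/R)\,p_8\cdots p_n.
\]
The first bound follows, since $510510/\phi(510510)<5.54$ and $p/(p-1)\leq p^{1/50}$ for $p\geq19$.

Next, $P(q)=P(1)\prod_{p\mid q}p/(p-1+p^{-1/3})$. The factors exceed $1$ and decrease along the primes. For $n\leq6$, therefore,
\[
P(q)\leq P(30030)=\frac{30030}{5760}\prod_{p\geq17}\Big(1+\frac{p^{-1/3}}{p-1}\Big)\leq\frac{30030}{5760}\,Z^{17/16},
\]
where $Z=\zeta(4/3)\prod_{p\leq13}(1-p^{-4/3})<3.601\cdot0.35156<1.266$. This gives $P(q)<6.7$. The prime $17$ brings in a factor less than $1.04<(510510/R)^{1/6}$, and each later prime $p$ a factor less than $p^{1/50}$.
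\end{proof}

\begin{lem}\label{l:H}
For $y\geq1$,
\[
H(y)\leq1+\frac13\log\frac{y+2}3,\qquad H(y)^3\leq1.031\,(y^{1/2}+y^{-1/2}).
\]
\end{lem}

\begin{proof}
For $m=6,12,18,\dots$, we have
\[
\frac1{m-1}\leq\frac13\log\frac{m+1}{m-3},\qquad\frac1{m-1}+\frac1{m+1}\leq\frac13\log\frac{m+3}{m-3};
\]
the first holds by convexity of $1/t$, and the second by comparing series in $1/m$. Summing gives the bound on $H(y)$. Since $1+t/3\leq2e^{t/6-1/2}$, we deduce that $H(y)^3\leq8e^{-3/2}\sqrt{(y+2)/3}$. Finally, $\sqrt{y+2}\leq y^{1/2}+y^{-1/2}$.
\end{proof}

\end{document}
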